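\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\RN}{{\mathbb R^N}}
\newcommand{\LN}{\mathbb L^{N+1}}
\newcommand{\HN}{\mathbb H^N}
\newcommand{\cS}{\mathcal S}
\newcommand{\e}{\varepsilon}
\newcommand{\n}{\nabla}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator*{\osc}{osc}

\begin{document}

\title[A Lorentz invariant gradient estimate]{A Lorentz invariant gradient estimate and the classification of entire solutions for the prescribed mean curvature equation in the Lorentz-Minkowski space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
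We study entire strictly spacelike solutions of
\[
-\dv\left(\frac{\n u}{\sqrt{1-|\n u|^2}}\right)=\rho\quad\text{in }\RN,\qquad N\ge3,
\]
with no condition at infinity. We first prove that the hyperbolic diameter of the Gauss image is at most a dimensional constant times the $L^{N,1}$ norm of $\rho$, computed with the area of the graph. We also give a local estimate for $\rho\in L^q$, $q>N$. Both estimates have optimal growth. We then show that, if $\rho\in L^q(\RN)\cap L^m(\RN)$ with $m\le N<q$, the entire solutions form a family of dimension exactly $N+1$, as they do for $\rho=0$. This fails for every $m>N$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\LN$ be the Lorentz-Minkowski space, that is, $\RN\times\R$ with the scalar product
\[
\langle (x,t),(y,s)\rangle=x\cdot y-ts .
\]
The graph $M$ of $u\in C^1(\RN)$ inherits a Riemannian metric exactly when $|\n u|<1$, and it has mean curvature $\rho$ when
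\begin{equation}\label{eq}
-\dv\left(\frac{\n u}{\sqrt{1-|\n u|^2}}\right)=\rho\quad\text{in }\RN .
\end{equation}
The same equation governs the electrostatic potential in the Born-Infeld theory. We assume $N\ge3$ throughout.

By the theorem of Calabi \cite{Ca} and Cheng and Yau \cite{CY}, the solutions with $\rho=0$ are affine, so they depend on $N+1$ parameters. For a nonzero constant $\rho$, Treibergs \cite{Tre} found an infinite dimensional family. Bartnik and Simon \cite{BS} solved the Dirichlet problem for bounded $\rho$. Hong and Yuan \cite{HY} proved that maximal graphs over exterior domains are asymptotic to spacelike hyperplanes. Cora, Iacopetti and Maniscalco \cite{CIM} showed that a graph whose mean curvature is bounded and in $L^N(M)$ cannot be asymptotic to a light cone.

For unbounded data on $\RN$, the theory has focused on the minimizer of the Born-Infeld energy among functions that vanish at infinity and have square integrable gradient \cite{BDP,BI19,Haa,BIMM}. Bonheure and Iacopetti \cite[Theorem 1.1]{BI} proved a local gradient estimate in terms of the $L^q$ norm of $\rho$, $q>N$, which is informative when that norm is small. They deduced that the minimizer is a strictly spacelike $W^{2,q}_{\rm loc}$ solution if $\rho\in L^q\cap L^m$ with $1\le m\le\frac{2N}{N+2}$, see \cite[Theorem 1.4]{BI}. De Filippis and Mingione \cite[Section 1.4]{DFM} recently reached the endpoint space $L^{N,1}$. They showed that the minimizer is $C^1$ and satisfies
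\begin{equation}\label{dfm}
\sup_{\RN}\,(1-|\n u|^2)^{-1/2}\le\exp\big(C\|\rho\|_{L^{N,1}(\RN)}\big),
\end{equation}
and they pointed out that this is a stable form of the Calabi-Cheng-Yau theorem within the finite energy class. The Calabi-Cheng-Yau theorem itself assumes nothing at infinity. Our aim is to obtain gradient estimates in that generality, and to use them to describe all entire solutions.

We use the following notation and terminology.
\begin{itemize}
\item $X,Y,Z$ are points of $\LN$; $B_r(x)$ is a ball in $\RN$, $B_r=B_r(0)$ and $\omega_N=|B_1|$. Constants depend only on $N$ unless another dependence is indicated.
\item $u:\RN\to\R$ is \emph{weakly spacelike} if it is $1$-Lipschitz, and \emph{lightlike} if it is affine with $|\n u|=1$.
\item $u$ is \emph{regular} in an open set $\Omega$ if $u\in C^1(\Omega)\cap W^{2,2}_{\rm loc}(\Omega)$ and $|\n u|<1$ in $\Omega$. Then \eqref{eq} defines its mean curvature $\rho\in L^2_{\rm loc}(\Omega)$. An \emph{entire solution} is a solution of \eqref{eq} which is regular in $\RN$.
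\item $F(p)=1-\sqrt{1-|p|^2}$. A \emph{local minimizer} is a weakly spacelike function that minimizes $\int_B(F(\n u)-\rho u)$ in every ball $B$, among weakly spacelike functions with the same boundary values.
\item $v=\sqrt{1-|\n u|^2}$ and $w=1/v$. The area element of $M$ is $dA=v\,dx$.
\item $\HN=\{T=(x,t);\ \langle T,T\rangle=-1,\ t>0\}$ carries the hyperbolic distance $d$, and $\|T-T'\|=2\sinh\frac{d(T,T')}2$. The Gauss map of $M$ is $\nu=w(\n u,1)\in\HN$.
\item $l(X,Y)=\langle X-Y,X-Y\rangle^{1/2}$ for $X,Y\in M$. The Lorentz ball is $L_R(X)=\{Y\in M;\ l(X,Y)<R\}$, and $K_R(x)$ is its projection on $\RN$ when $X=(x,u(x))$.
\item $\|f\|_{L^{N,\kappa}}=\big(\int_0^\infty(t^{1/N}f^*(t))^\kappa\frac{dt}t\big)^{1/\kappa}$, where $f^*$ is the decreasing rearrangement of $|f|$. Norms on subsets of $M$ always refer to $dA$.
\end{itemize}

\begin{theorem}\label{thm1}
Let $u$ be an entire solution of \eqref{eq} with $\rho\in L^{N,1}(M)$. Then the Gauss map has a limit $\nu_\infty\in\HN$ at infinity, and
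\begin{equation}\label{main}
\sup_M d(\nu,\nu_\infty)\le C\,\|\rho\|_{L^{N,1}(M)},
\end{equation}
where $C$ depends only on $N$.
\end{theorem}

Both sides of \eqref{main} are invariant under Lorentz transformations and dilations. For $\rho=0$ the estimate reduces to the Calabi-Cheng-Yau theorem, which we use in the proof. Since $dA\le dx$, it contains \eqref{dfm}. It also gives the linear rate for small data, where \eqref{dfm} gives a square root. For $q>N$ we have the following local estimate.

\begin{theorem}\label{thm2}
Let $N<q<\infty$ and $\alpha=1-N/q$. Let $u$ be an entire solution with $\rho\in L^q_{\rm loc}(\RN)$. Given $X,Y\in M$ and $R>0$, set
\[
r=\min\Big\{R,\ \|\rho\|_{L^q(L_R(X)\cup L_R(Y))}^{-1/\alpha}\Big\}.
\]
Then, with $C=C(N,q)$,
\begin{equation}\label{two}
\|\nu(X)-\nu(Y)\|\le C\max\left\{\Big(\frac{l(X,Y)}r\Big)^{\alpha},\ \frac{l(X,Y)}r\right\}.
\end{equation}
Moreover, if $X=Y=(x,u(x))$, then
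\begin{equation}\label{one}
\frac1{\sqrt{1-|\n u(x)|^2}}\le 3+\frac Cr\osc_{K_R(x)}u .
\end{equation}
\end{theorem}

In contrast with \cite[Theorem 1.1]{BI}, these inequalities bound the gradient whatever the size of $\rho$, and they involve only its intrinsic norm. On the other hand, our constants come from a compactness argument and are not explicit.

Our second main result extends the Bernstein property to nonzero data. Let $\cS$ be the set of all entire solutions for a given $\rho$, with the topology of locally uniform convergence.

\begin{theorem}\label{thm3}
Let $\rho\in L^{N,\kappa}(\RN)\cap L^{N,1}_{\rm loc}(\RN)$ with $1\le\kappa<\infty$.
\begin{itemize}
\item[(i)] $\cS$ is homeomorphic to $\R^{N+1}$, and it contains every local minimizer that is not lightlike.
\item[(ii)] If $\kappa=1$, then $u\mapsto\big(u(0),\lim_{|x|\to\infty}\n u(x)\big)$ is a bijection from $\cS$ onto $\R\times B_1$.
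\end{itemize}
\end{theorem}

The parameters in (i) are $u(0)$ and the direction of a hyperplane that fits $M$ at a large fixed scale. For $m\le N<q$ we have $L^q\cap L^m\subset L^N=L^{N,N}$, and $L^q\cap L^m\subset L^{N,1}$ if $m<N$. Hence \cite[Theorem 1.4]{BI} extends as follows.

\begin{corollary}\label{cor}
Let $\rho\in L^q(\RN)\cap L^m(\RN)$ with $1\le m\le N<q<\infty$. The local minimizers that are not lightlike are strictly spacelike $W^{2,q}_{\rm loc}$ solutions of \eqref{eq}, and they form a space homeomorphic to $\R^{N+1}$. If $m<N$, there is exactly one of them, up to additive constants, for each slope $p\in B_1$ at infinity.
\end{corollary}

These results are sharp in the following sense.

\begin{proposition}\label{sharp}\
\begin{itemize}
\item[(i)] For each $n\in\mathbb N$ there is a smooth entire solution with $\|\rho\|_{L^{N,1}(M)}\le Cn$ and $\sup d(\nu,\nu_\infty)\ge n$.
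\item[(ii)] If $\kappa>1$, then $\sup d(\nu,\nu_\infty)$ can be arbitrarily large while $\rho\in C^\infty_c$ and $\|\rho\|_{L^{N,\kappa}(M)}$ is arbitrarily small.
\item[(iii)] The second term in \eqref{two} cannot be replaced by a lower power of $l(X,Y)/r$.
\item[(iv)] For each $n$ there is a smooth $\rho=O(1/|x|)$ such that $\cS$ contains a topological ball of dimension $n$. Thus Theorem \ref{thm3} fails for $\kappa=\infty$, and Corollary \ref{cor} fails for every $m>N$.
\end{itemize}
\end{proposition}

Our strategy is to let the Lorentz frame vary with the scale. At each scale, Brouwer's theorem provides a frame in which $M$ has mean slope zero. If the rescaled mean curvature is small, a compactness argument shows that $M$ is almost horizontal in that frame. The difficulty is that $dA$ degenerates near null directions, and we overcome it with an energy estimate inside light cones. At the other scales no equation is needed: the absence of timelike chords in $M$ limits how fast the frame can move. Counting those scales gives \eqref{main}.

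Several of the tools are borrowed. Test functions built on the Lorentz distance go back to \cite{CY,BS}, see also \cite{BIMM}. Lemma \ref{down} follows the comparison scheme of nonlinear potential theory \cite{DM}, with the truncations of \cite{BG}. Proposition \ref{uniq} adapts the three annuli argument of Simon \cite{Si}.

Section 2 collects known results and elementary facts on changes of frame. Section 3 contains the flatness estimates, and Section 4 the proofs of Theorems \ref{thm1} and \ref{thm2}. Theorem \ref{thm3} is proved in Section 5 and Proposition \ref{sharp} in Section 6.

\section{Preliminaries on entire graphs in $\LN$}

Let $B$ be a ball, $\varphi$ weakly spacelike and $\rho\in L^1(B)$. Since $D^2F\ge I$, the functional $\int_B(F(\n u)-\rho u)$ has a unique minimizer among weakly spacelike functions equal to $\varphi$ outside $B$. We call it the minimizer for $(\varphi,\rho)$ in $B$. By convexity, a function that is regular near $\overline B$ is the minimizer for its own data.

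\begin{proposition}\label{known}\
\begin{itemize}
\item[(a)] The minimizer is nondecreasing in $\varphi|_{\partial B}$ and in $\rho$. As an element of $C(\overline B)$ it depends continuously on $(\varphi,\rho)\in C(\partial B)\times L^1(B)$.
\item[(b)] If $\rho\in L^\infty(B)$ and $|\varphi(x)-\varphi(y)|<|x-y|$ for distinct $x,y\in\partial B$, the minimizer is regular in $B$ and has mean curvature $\rho$. It is smooth if $\rho=0$.
\item[(c)] There are $\gamma,c>0$ such that, if $u$ is regular in $B$ with $\rho=0$ and $K_{2R}(x)\Subset B$, then $v^\gamma(x)\ge cR^{-N}\int_{K_R(x)}v^{\gamma+1}$.
\item[(d)] Every local minimizer on $\RN$ with $\rho=0$ is affine.
\end{itemize}
\end{proposition}

For (b) and (c) see \cite[Theorem 4.1 and Lemma 2.1]{BS}. Part (d) is Bartnik's form of the Calabi-Cheng-Yau theorem, see \cite[Theorem F]{Ec}. The monotonicity in (a) follows from uniqueness, using the minimum and the maximum of two minimizers as competitors. It gives continuity in $\varphi$, uniformly in $\rho$. For fixed $\varphi$, uniform convexity gives $\int_B|\n(u-u')|^2\le\int_B(\rho-\rho')(u-u')$, whence continuity in $\rho$.

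We also use standard linear theory \cite[Chapters 8 and 9]{GT}. A $C^1$ weak solution of \eqref{eq} with $|\n u|<1$ and $\rho\in L^2_{\rm loc}$ is regular. If $u\in C^1\cap W^{2,2}_{\rm loc}$ solves $a:D^2u=f\in L^q_{\rm loc}$, with $a$ continuous and positive definite and $2\le q<\infty$, then $u\in W^{2,q}_{\rm loc}$. If moreover $a$ is close enough to a constant positive matrix $a_0$, in terms of $N,q,a_0$, then
\begin{equation}\label{CZ}
\|D^2u\|_{L^q(B_r)}\le C(N,q,a_0)\big(\|f\|_{L^q(B_{2r})}+r^{-2}\|u\|_{L^q(B_{2r})}\big).
\end{equation}

We call the elements of $\HN$ \emph{frames}. For $p\in B_1$ let $W_p=(1-|p|^2)^{-1/2}$ and $T_p=W_p(p,1)$. Let $Q_p$ be the linear map of $\RN$ that multiplies $p$ by $W_p$ and fixes $p^\perp$. The boost taking $T_0$ to $T_p$ is
\begin{equation}\label{boost}
\Lambda_p(y,\tau)=\big(Q_p(y+\tau p),\,W_p(\tau+p\cdot y)\big),\qquad\Lambda_p^{-1}=\Lambda_{-p}.
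\end{equation}
Let $M$ be the graph of a weakly spacelike $u$. Every timelike line meets $M$ exactly once. Hence, for $X\in M$ and $T=T_p$, the set $\Lambda_p^{-1}(M-X)$ is the graph of a weakly spacelike function $u_{X,T}$ with $u_{X,T}(0)=0$. This function depends continuously on $(u,X,T)$ for locally uniform convergence. Regularity at a point of $M$, the mean curvature and $dA$ do not depend on the frame, and $|\n u_{X,T}|=\tanh d(\nu,T)$ at regular points. Let $D(X,T,r)$ be the part of $M$ that corresponds to the graph of $u_{X,T}$ over $B_r$. Its area is at most $\omega_Nr^N$, and
\begin{equation}\label{incl}
D(X,T,r)\subset L_r(X),\qquad D(X,T,r)\subset D\big(X,T',e^{d(T,T')}r\big).
\end{equation}

For a weakly spacelike $u$ with $u(0)=0$ we set
\[
G(r)=\fint_{B_r}|\n u|,\qquad P(r)=\frac{N+2}{r^2}\fint_{B_r}u(y)\,y\,dy,\qquad H(r)=\Big(r^{2-N}\int_{B_r}\rho^2v\Big)^{1/2},
\]
the last one when $u$ is regular in $B_r$. An integration by parts shows that $P(r)$ is the mean of $\n u$ with weight $r^2-|y|^2$. We put $P(0)=\n u(0)$ if $u$ is regular near $0$. We have
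\begin{equation}\label{elem}
|P(r)-\xi|\le N\fint_{B_r}|\n u-\xi|,\qquad\sup_{B_r}|u|\le CrG(r)^{\frac1{N+1}},\qquad H(r)\le C\int_r^{2r}H\,\frac{dt}t ,
\end{equation}
where $\xi\in\RN$ is arbitrary and the second bound is Morrey's inequality. The same quantities for $u_{X,T}$ are denoted by $G(X,T,r)$, $P(X,T,r)$ and $H(X,T,r)$.

If $D(X,T,r)\subset E\subset M$ and $\rho^*$ is the rearrangement of $\rho|_E$, then
\begin{equation}\label{beta}
H(X,T,r)\le\beta(r):=\Big(r^{2-N}\int_0^{\omega_Nr^N}(\rho^*)^2\Big)^{1/2},\qquad\int_0^\infty\beta\,\frac{dr}r\le C\|\rho\|_{L^{N,1}(E)} .
\end{equation}
The second bound follows from $(\int_0^a(\rho^*)^2)^{1/2}\le\int_0^at^{-1/2}\rho^*\,dt$ and Fubini's theorem, since $N>2$.

\begin{definition}
A frame $T$ is \emph{balanced} at $(X,r)$ if $P(X,T,r)=0$. It is \emph{adapted} at $(X,r)$ if $|u_{X,T}|\le r/2$ in $B_r$.
\end{definition}

\begin{lemma}\label{null}
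Let $u$ be weakly spacelike with $u(0)=0$. If both $\{u(x)=|x|\}$ and $\{u(x)=-|x|\}$ are unbounded, then $u$ is lightlike.
\end{lemma}

\begin{proof}
The two sets are closed and star-shaped, so there are unit vectors $\xi_\pm$ with $u(t\xi_\pm)=\pm t$ for all $t>0$. Letting $t\to\infty$ in $t-|x-t\xi_+|\le u(x)\le|x-t\xi_-|-t$ gives $\xi_+\cdot x\le u(x)\le-\xi_-\cdot x$ for all $x$. Hence $u(x)=\xi_+\cdot x$.
\end{proof}

\begin{lemma}\label{bal}
If $u$ is an entire solution, $X\in M$ and $r>0$, there is a frame balanced at $(X,r)$.
\end{lemma}

\begin{proof}
Assume $X=0$. Let $p\to\xi\in\partial B_1$ and put $a=\n u(0)\cdot\xi\in(-1,1)$. For $t\in\R$, the image under $\Lambda_{-p}$ of the point of $M$ over $tp/W_p$ tends to $t(1-a)(\xi,-1)$. By Lemma \ref{null}, $u_{0,T_p}(y)\to-\xi\cdot y$. So $p\mapsto P(0,T_p,r)$ extends continuously to $\overline B_1$ and equals $-p$ on the boundary. By Brouwer's theorem it has a zero.
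\end{proof}

Let $|Z|_T$ be the length of the orthogonal projection of $Z$ on $T^\perp$. If $Z,Z'$ are differences of points of $M$, then $|\langle Z,T\rangle|\le|Z|_T$ and $|\langle Z,Z'\rangle|\le2|Z|_T|Z'|_T$.

\begin{lemma}\label{adapt}
Let $u$ be weakly spacelike, $T$ adapted at $(X,r)$, $T'\in\HN$ and $d=d(T,T')$.
\begin{itemize}
\item[(i)] $|Z-X|_T\le\max\{r,2l(Z,X)^2/r\}$ for all $Z\in M$.
\item[(ii)] There are $Z_\pm\in M$ with $|Z_\pm-X|_T=r$ and $\pm\langle Z_\pm-X,T'\rangle\ge\frac r4(e^d-3)$.
\item[(iii)] If $T'$ is adapted at $(Y,r')$, then $e^d\le C\big(r^2+r'^2+l(X,Y)^2\big)/(rr')$.
\end{itemize}
\end{lemma}

\begin{proof}
We may assume $X=0$ and $T=T_0$. For $|y|\ge r$ we have $|y|-|u(y)|\ge r/2$, so $|y|^2-u(y)^2\ge r|y|/2$. This proves (i). For (ii), write $T'=(\xi\sinh d,\cosh d)$ with $|\xi|=1$ and take $Z_\pm$ over $\pm r\xi$. Then $\pm\langle Z_\pm,T'\rangle\ge r(\sinh d-\frac12\cosh d)$.

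For (iii), put $l=l(X,Y)$ and let $Z$ be the point $Z_+$ given by (ii) when the roles of $(X,T,r)$ and $(Y,T',r')$ are exchanged. By (i) for $T'$,
\[
l(Z,X)^2\le r'^2+l^2+4r'|X-Y|_{T'}\le5r'^2+9l^2 .
\]
By (i) for $T$, we get $\frac{r'}4(e^d-3)\le|Z-X|_T+|Y-X|_T\le C(r^2+r'^2+l^2)/r$.
\end{proof}

\section{Flatness estimates in a fixed frame}

In this section all functions $u,u_k$ are weakly spacelike on $\RN$. We begin with the energy estimate.

\begin{lemma}\label{energy}
Let $u$ be regular in $B_R$, and let $t_0\in\R$ be such that $\phi(x)=t_0-u(x)-|x|$ is negative on $\partial B_R$. Then, for $\eta>0$,
\[
\int_{B_R\cap\{\phi\ge\eta\}}w\le C(N,R)\,\eta^{-4}\Big(1+\int_{B_R}\rho^2v\Big).
\]
\end{lemma}

\begin{proof}
Put $Z=(x,u(x)-t_0)$, $f=-\langle Z,Z\rangle$ and $\zeta=\langle Z,\nu\rangle$. Since $\Delta_MZ=-\rho\nu$,
\[
\Delta_Mf=-2N+2\rho\zeta,\qquad|\n^Mf|^2=4(\zeta^2-f).
\]
The set $U=B_R\cap\{\phi>0\}$ is relatively compact in $B_R$, with $0<f\le4R^2$ in $U$ and $f=0$ on $\partial U$. Testing the first identity with $f^2$ on $U$ gives
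\[
8\int_Uf\zeta^2dA=\int_U\big((2N+8)f^2-2f^2\rho\zeta\big)dA\le\int_U\Big((2N+8)f^2+4f\zeta^2+\tfrac14f^3\rho^2\Big)dA .
\]
Where $\phi\ge\eta$ we have $f\ge\eta^2$ and $\zeta=w(x\cdot\n u+t_0-u)\ge\eta w$. The claim follows because $w^2dA=w\,dx$.
\end{proof}

\begin{lemma}\label{limit}
Let $u_k$ be regular in $B_k$, with $\int_{B_R}\rho_k^2v_k\to0$ for every $R$, and let $u_k\to u$ locally uniformly. Then $u$ is affine. If $u$ is not lightlike, then $\n u_k\to\n u$ in $L^2_{\rm loc}$.
\end{lemma}

\begin{proof}
Assume that $u$ is not lightlike. We first show that $(w_k)$ is bounded in $L^1$ near any given point, which we take to be the origin, with $u(0)=0$. By Lemma \ref{null}, after changing all signs if necessary, there are $R,\eta>0$ such that $u\ge-R+4\eta$ on $\partial B_R$. For large $k$, Lemma \ref{energy} applies to $u_k$ with $t_0=3\eta$, and $\phi\ge\eta$ in $B_{\eta/2}$. This gives the bound.

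By the Cauchy-Schwarz inequality, $\rho_k\to0$ in $L^1_{\rm loc}$. Proposition \ref{known}(a),(d) shows that $u$ is affine, with gradient $p\in B_1$. For $0\le\chi\in C^\infty_c$, we test the equations with $\chi(u_k-u)$ and use $D^2F\ge I$:
\[
\int\chi|\n u_k-p|^2\le\int|u_k-u|\big(\chi|\rho_k|+(w_k+W_p)|\n\chi|\big)\to0.\qedhere
\]
\end{proof}

The next lemma carries flatness from large scales to small ones. A mean over $B_0$ stands for the value at the origin.

\begin{lemma}\label{down}
There are $\delta_0\in(0,1)$ and $C_0\ge1$ with the following property. Let $u$ be regular in $B_{2r}$ with $u(0)=0$, let $0\le s\le r$ and $J=\int_s^{2r}H\frac{dt}t$. If $G(r)+J\le\delta_0$, then
\begin{equation}\label{dn}
\fint_{B_t}|\n u-\xi|\le C_0\Big(\fint_{B_r}|\n u-\xi|+J\Big)\qquad\text{for all }t\in[s,r],\ \xi\in\RN .
\end{equation}
\end{lemma}

\begin{proof}
Let $E(t)=\fint_{B_t}|\n u-\fint_{B_t}\n u|$. We claim that there is $\sigma\in(0,\frac1{16})$ such that
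\begin{equation}\label{step}
E(\sigma t)\le\tfrac12E(t)+CH(t)\qquad\text{whenever }\sup_{B_t}|u|\le\tfrac t{16}\text{ and }H(t)\le1 .
\end{equation}
By scaling, let $t=1$. Lemma \ref{energy} with $R=1$ and $t_0=3/4$ gives $\int_{B_{1/2}}w\le C$. Hence $\mu:=\int_{B_{1/2}}|\rho|\le CH(1)$.

Let $h$ be the minimizer for $(u,0)$ in $B_{1/2}$. It is smooth there, and $|h|\le1/16$. Lemma \ref{energy} with $R=1/2$ and $t_0=3/8$ gives $\int_{B_{1/4}}w_h\le C$. For $x\in B_{1/8}$, the Lorentz balls of $h$ satisfy $B_{1/8}(x)\subset K_{1/8}(x)$ and $K_{1/4}(x)\Subset B_{1/2}$. So Proposition \ref{known}(c) and Jensen's inequality give $v_h\ge c>0$ in $B_{1/8}$. The derivatives of $h$ therefore solve a uniformly elliptic equation there. By the De Giorgi-Nash-Moser estimates, for some $\alpha_0>0$,
\begin{equation}\label{dg}
\osc_{B_\sigma}\n h\le C\sigma^{\alpha_0}\int_{B_{1/8}}|\n h-\xi|\qquad\text{for all }\xi\in\RN,\ \sigma\le\tfrac1{16}.
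\end{equation}

Put $z=u-h$. Testing both equations with $\operatorname{sign}(z)\min\{(|z|-\eta)_+,k\}$ and letting $\eta\to0$ gives $\int_{\{|z|<k\}}|\n z|^2\le k\mu$ for all $k>0$. By Sobolev's inequality,
\[
|\{|\n z|>a\}|\le k\mu a^{-2}+C(\mu/k)^{\frac N{N-2}} .
\]
Optimizing in $k$ bounds this by $C(\mu/a)^{N/(N-1)}$, so $\int_{B_{1/2}}|\n z|\le C\mu$. With \eqref{dg} we get $E(\sigma)\le C\sigma^{\alpha_0}E(1)+C\sigma^{-N}H(1)$, and \eqref{step} follows for small $\sigma$.

By \eqref{elem} there is $\delta_1$ such that $G(t)\le\delta_1$ implies $\sup_{B_t}|u|\le t/16$. Let $t_j=\sigma^jr$. Suppose that $t_n\ge s$ and that $G(t_j)\le\delta_1$ for $j\le n$. For small $\delta_0$ we have $\sum_{j\le n}H(t_j)\le CJ\le1$, and \eqref{step} gives $\sum_{j\le n+1}E(t_j)\le2E(r)+CJ$. The means of $\n u$ over $B_{t_j}$ and $B_{t_{j+1}}$ differ by at most $\sigma^{-N}E(t_j)$. Hence the inequality in \eqref{dn} holds for $t_{n+1}\le t\le r$, with a constant independent of $n$. Taking $\xi=0$ gives $G(t_{n+1})\le C_0\delta_0\le\delta_1$ if $\delta_0$ is small. We conclude by induction.
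\end{proof}

The two previous lemmas together carry flatness in the opposite direction.

\begin{proposition}\label{up}
For every $\delta>0$ there are $\e>0$ and $\lambda\ge2$ with the following property. Let $u$ be regular in $B_{\lambda R}$ with $u(0)=0$, and let $0\le s\le R$. If $P(s)=0$ and $\int_s^{\lambda R}H\frac{dt}t\le\e$, then $G(r)\le\delta$ for all $r\in[s,R]$.
\end{proposition}

\begin{proof}
Assume $\delta\le\delta_0$ and put $\delta'=\delta/(8NC_0)$. Lemma \ref{limit}, scaling and a contradiction argument give $\e'>0$ and $\lambda'\ge1$ such that
\[
|P(r)|\le\tfrac12\ \text{ and }\ H(\lambda'r)\le\e'\quad\Longrightarrow\quad\fint_{B_r}|\n u-P(r)|\le\delta' .
\]
Let $\lambda=2\lambda'$. By \eqref{elem} we can choose $\e\le\delta'$ so that $H(\lambda'r)\le\e'$ for all positive $r\in[s,R]$. If $|P(r)|\le\delta/2$ for such an $r$, then $G(r)+\e\le\delta$. Lemma \ref{down} with $\xi=P(r)$ and \eqref{elem} then give
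\[
|P(r)|=|P(s)-P(r)|\le2NC_0\delta'=\delta/4 .
\]
So the continuous function $|P|$ vanishes at $s$ and omits $(\delta/4,\delta/2]$. Therefore $|P|\le\delta/4$ and $G\le\delta$ on $[s,R]$.
\end{proof}

\begin{corollary}\label{eps}
For every $\delta>0$ there are $\e>0$ and $\lambda\ge2$ with the following property. If $M$ is regular at $X$ and in $D=D(X,\nu(X),\lambda r)$, and $\|\rho\|_{L^{N,1}(D)}\le\e$, then $|\n u_{X,\nu(X)}|\le\delta$ in $B_r$.
\end{corollary}

\begin{proof}
By \eqref{beta} and Proposition \ref{up} with $s=0$, we can make $G(X,\nu(X),2r)$ as small as we wish. We then apply Lemma \ref{down}, with $s=0$ and $\xi=0$, in the balls $B_r(y)$ with $y\in B_r$.
\end{proof}

\section{Proof of the gradient estimates}

The following estimate, which needs no smallness, is the source of the linear bound in \eqref{main}.

\begin{proposition}\label{drift}
Let $u$ be an entire solution and $X\in M$. Assume $H(X,S,t)\le\beta(t)$ for all $S\in\HN$ and $t>0$. If $T$ is adapted at $(X,s)$ and $T'$ is adapted at $(X,r)$, where $0<s\le r$, then
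\[
d(T,T')\le C\Big(1+\int_s^r\beta\,\frac{dt}t\Big).
\]
\end{proposition}

\begin{proof}
By \eqref{elem}, we can fix $\delta$ so that $G(X,S,t)\le\delta$ implies that $S$ is adapted at $(X,t)$. Let $\e,\lambda$ be given by Proposition \ref{up}. Choose $s=s_0\le\dots\le s_n=r$ with
\[
\int_{s_i}^{s_{i+1}}\beta\,\frac{dt}t\le\e,\qquad n\le1+\frac1\e\int_s^r\beta\,\frac{dt}t .
\]
Call $[s_i,s_{i+1}]$ long if $s_{i+1}\ge\lambda s_i$, and short otherwise. For each long interval let $S_i$ be balanced at $(X,s_i)$. By Proposition \ref{up}, $S_i$ is adapted at all radii in $[s_i,s_{i+1}/\lambda]$.

List $T$, then the frames $S_i$ in order, then $T'$. Two consecutive frames of the list that are separated by $k$ short intervals are adapted at two radii whose ratio is at most $\lambda^{k+1}$. By Lemma \ref{adapt}(iii) their distance is at most $C(k+1)$. Summing gives $d(T,T')\le C(n+1)$.
\end{proof}

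\begin{proof}[Proof of Theorem \ref{thm1}]
Let $\mathcal N=\|\rho\|_{L^{N,1}(M)}$, let $\beta$ be given by \eqref{beta} with $E=M$, and fix $X\in M$.

\textbf{Step 1:} the limit exists. Let $\delta$ be small, let $\e$ be as in Proposition \ref{up}, and choose $s>0$ with $\int_s^\infty\beta\frac{dt}t\le\e$. If $T$ is balanced at $(X,s)$, then $G(X,T,r)\le\delta$ for all $r\ge s$. Let $Y\in M$ with $|Y-X|_T=4r\ge s$. Then $G(Y,T,r)\le5^N\delta$, and by \eqref{beta}
\[
\int_0^{2r}H(Y,T,t)\frac{dt}t\le C\|\rho\|_{L^{N,1}(M\setminus D(X,T,2r))},
\]
which tends to zero as $r\to\infty$. Lemma \ref{down} yields $\limsup_{Y\to\infty}\tanh d(\nu(Y),T)\le C\delta$. Since $\delta$ is arbitrary, $\nu$ satisfies the Cauchy criterion at infinity.

\textbf{Step 2:} the estimate. By Step 1, $G(X,\nu_\infty,r)\to0$ as $r\to\infty$. So $\nu_\infty$ is adapted at $(X,r)$ for large $r$, while $\nu(X)$ is adapted at $(X,s)$ for small $s$. Proposition \ref{drift} gives $d(\nu(X),\nu_\infty)\le C(1+\mathcal N)$. This proves \eqref{main} unless $\mathcal N$ is small. In that case Lemma \ref{down} in the frame $\nu_\infty$, with $s=0$, $\xi=0$ and $r\to\infty$, gives $\tanh d(\nu(X),\nu_\infty)\le C\mathcal N$.
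\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
For $t\le R$, \eqref{incl} and H\"older's inequality give
\[
\|\rho\|_{L^{N,1}(D(X,\nu(X),t))}\le Ct^\alpha\|\rho\|_{L^q(L_R(X))}\le C(t/r)^\alpha .
\]
Fix a small $\delta=\delta(N,q)\le\frac12$. By Corollary \ref{eps} there is $c=c(N,q)\in(0,\frac12)$ such that $\hat u=u_{X,\nu(X)}$ satisfies $|\n\hat u|\le\delta$ in $B_{2s}$, where $s=cr$. In particular $\nu(X)$ is adapted at $(X,s)$, and likewise $\nu(Y)$ at $(Y,s)$. Lemma \ref{adapt}(ii) with $T'=T_0$ gives $\osc_{K_R(x)}u\ge\frac s2(w(x)-3)$, which is \eqref{one}.

Let $l=l(X,Y)$. If $l\ge s/2$, Lemma \ref{adapt}(iii) gives
\[
\|\nu(X)-\nu(Y)\|\le e^{d(\nu(X),\nu(Y))/2}\le Cl/s .
\]
If $l<s/2$, then by Lemma \ref{adapt}(i) the point $Y$ corresponds to some $y\in\overline B_s$, and $|y|\le2l$ because $|\hat u(y)|\le|y|/2$. Applying \eqref{CZ} to $D^2F(\n\hat u):D^2\hat u=-\rho$ gives $\|D^2\hat u\|_{L^q(B_s)}\le Cs^{-\alpha}$. Since $\n\hat u(0)=0$, Morrey's inequality yields
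\[
\|\nu(X)-\nu(Y)\|\le C|\n\hat u(y)|\le C(l/s)^\alpha.\qedhere
\]
\end{proof}

\section{Classification of entire solutions}

In this section $\rho$ is as in Theorem \ref{thm3}, $\rho^{(n)}$ is its truncation at the levels $\pm n$, and $\cS_0=\{u\in\cS;\ u(0)=0\}$. Constants may depend on $\rho$, but not on the solution.

\begin{lemma}\label{comp}
Let $u_k$ be weakly spacelike and regular in $B_k$, with $|\rho_k|\le|\rho|$ and $\rho_k\to\rho$ a.e. If $u_k\to u$ locally uniformly and $u$ is not lightlike, then $u\in\cS$.
\end{lemma}

\begin{proof}
Suppose that, along a subsequence, $x_k\to x_0$ and $w_k(x_k)\to\infty$. Fix $R>0$ and put $X_k=(x_k,u_k(x_k))$ and $r_k=R/w_k(x_k)$. Let $\lambda$ be given by Corollary \ref{eps} with $\delta=1/2$. By \eqref{incl}, the set $D(X_k,\nu_k(X_k),\lambda r_k)$ lies over $B_{2\lambda R}(x_k)$, and its area tends to zero. Since $\rho\in L^{N,1}_{\rm loc}$ and $dA\le dx$, the $L^{N,1}$ norm of $\rho_k$ on this set tends to zero. Thus $\nu_k(X_k)$ is adapted at $(X_k,r_k)$ for large $k$.

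By Lemma \ref{adapt}(ii) with $T'=T_0$, the graph of $u_k$ over $\overline B_{2R}(x_k)$ contains two points at Lorentz distance at most $r_k$ from $X_k$, one higher and one lower than $X_k$ by at least $R/4-o(1)$. In the limit, each of the sets $\{u(x)-u(x_0)=\pm|x-x_0|\}$ has a point outside $B_{R/4}(x_0)$. As $R$ is arbitrary, this contradicts Lemma \ref{null}.

So $(w_k)$ is locally uniformly bounded. Corollary \ref{eps} and \eqref{incl} now show that $(\n u_k)$ is locally equicontinuous. Hence $u$ is a $C^1$ weak solution with $|\n u|<1$.
\end{proof}

\begin{lemma}\label{exist}
For every $T\in\HN$ and $s>0$ there is $u\in\cS_0$ for which $T$ is balanced at $(0,s)$.
\end{lemma}

\begin{proof}
Fix $k$. For $\xi\in\overline B_1$, let $U_\xi$ be the minimizer for $(\xi\cdot x,\rho^{(k)})$ in $B_k$, minus its value at the origin. The vector $P(0,T,s)$ associated with $U_\xi$ is continuous in $\xi$. For $|\xi|=1$ the only competitor is $\xi\cdot x$. On $\partial B_1$ our map is therefore the homeomorphism of $\partial B_1$ that describes the action of a boost on lightlike hyperplanes. By degree theory it vanishes at some $\xi\in B_1$. The corresponding function $u_k=U_\xi$ is regular in $B_k$. A subsequence converges to a function for which $T$ is balanced at $(0,s)$. Such a function is not lightlike, so Lemma \ref{comp} applies.
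\end{proof}

From now on $\beta$ is defined as in \eqref{beta}, using the rearrangement of $\rho$ for Lebesgue measure. Then $H(X,T,r)\le\beta(r)$ for every solution and every frame. Since $\kappa<\infty$, the function $t^{1/N}\rho^*(t)$ is bounded and tends to zero at $0$ and at $\infty$. By dominated convergence the same is true of $\beta$. Hence Proposition \ref{drift} gives, for each $\eta>0$,
\begin{equation}\label{slow}
e^{d(T,T')}\le C_\eta(r/s)^\eta\qquad\text{if $T$ is adapted at $(X,s)$, $T'$ at $(X,r)$, and $s\le r$.}
\end{equation}

Let $u_k\in\cS_0$, $r_k\to\infty$, and let $S_k$ be balanced for $u_k$ at $(0,r_k)$. By Lemma \ref{limit},
\begin{equation}\label{bd}
r_k^{-1}(u_k)_{0,S_k}(r_k\,\cdot)\to0\quad\text{locally uniformly.}
\end{equation}
If $S_k'$ is balanced for $u_k$ at a radius in $[r_k/2,2r_k]$, then
\begin{equation}\label{near}
d(S_k,S_k')\to0 .
\end{equation}
Indeed, this distance is bounded by Lemma \ref{adapt}(iii). Seen from the frame $S_k$, every limit of $S_k'$ is then normal to the hyperplane obtained in \eqref{bd}.

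\begin{lemma}\label{theta}
There is $s_0$ such that, for $s\ge s_0$, each $u\in\cS_0$ has exactly one frame $\Theta_s(u)$ balanced at $(0,s)$. This frame is adapted at $(0,s)$, and $\Theta_s:\cS_0\to\HN$ is continuous.
\end{lemma}

\begin{proof}
Suppose that there are two distinct balanced frames along a sequence of solutions and of radii $s\to\infty$. Let $\tau,\tau'\to0$ be the two rescaled functions in \eqref{bd}. Up to a rotation, $\Lambda_\xi$ maps the graph of $\tau'$ onto that of $\tau$, where $\xi\ne0$, and $\xi\to0$ by \eqref{near}. By \eqref{boost},
\[
W_\xi\big(\tau'(y)+\xi\cdot y\big)=\tau\big(Q_\xi(y+\tau'(y)\xi)\big).
\]
Since $\tau$ is $1$-Lipschitz, $\tau'(y)+\xi\cdot y=\tau(y)+o(|\xi|)$ uniformly in $B_1$. Multiplying by $y$ and integrating gives $\xi=o(|\xi|)$, a contradiction.

By \eqref{bd} we may assume that $|u_{0,\Theta_s(u)}|\le s/4$ in $B_s$ for all $u\in\cS_0$. If $u_k\to u$ in $\cS_0$, then $\Theta_s(u)$ is eventually adapted for $u_k$ as well. So $\Theta_s(u_k)$ is bounded by Lemma \ref{adapt}(iii), and its limit points are balanced for $u$.
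\end{proof}

When $\kappa>1$ we have no uniform pointwise bound for the Gauss map. The following lemma is the substitute.

\begin{lemma}\label{mom}
For every $n\ge1$ there is $C_n$ with the following property. If $u\in\cS$ and $|u_{X,T}|\le r/4$ in $B_{2r}$, then $\fint_{B_r}e^{n\,d(\nu,T)}dy\le C_n$, where $M$ is parametrized as the graph of $u_{X,T}$.
\end{lemma}

\begin{proof}
Work in the frame $T$ and rescale so that $r=1$. This affects neither \eqref{slow} nor the bound $H\le\sup\beta$. Let $\mathcal M$ be the Hardy-Littlewood maximal function of $\rho^2v\mathbf 1_{B_2}$. The weak type $(1,1)$ inequality gives $\int_{B_1}\mathcal M^{1/2}\le C$.

Let $Y$ be the point over $y\in B_1$, so that $T$ is adapted at $(Y,1)$. Put $K=e^{d(\nu(Y),T)}$ and $s=K^{-n-N}$. By \eqref{slow} with $\eta=\frac1{2(n+N)}$, the frame $\nu(Y)$ is not adapted at $(Y,s)$ if $K$ exceeds a constant depending on $n$. In that case Proposition \ref{up} gives $\int_0^{\lambda s}H(Y,\nu(Y),t)\frac{dt}t>\e$, with dimensional constants $\e,\lambda$. We may also assume $K\lambda s\le1$. For $t\le\lambda s$, the set $D(Y,\nu(Y),t)$ lies over $B_{Kt}(y)\subset B_2$, so
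\[
H(Y,\nu(Y),t)^2\le\omega_Nt^2K^N\mathcal M(y).
\]
Hence $\e\le CsK^{N/2}\mathcal M(y)^{1/2}$. In all cases $K^n\le C_n(1+\mathcal M(y)^{1/2})$.
\end{proof}

We shall use Trudinger's local boundedness theorem \cite{Tru} in the following form. If $h$ solves $\dv(a\n h)=0$ in a ball $B$, with $a$ symmetric and $\mu^{-1}I\le a\le\mu I$ for a function $\mu$, then $\sup_{B'}|h|\le C\|h\|_{L^2(B)}$ for $B'\Subset B$. Here $C$ depends only on $B$, $B'$ and $\|\mu\|_{L^{2N}(B)}$.

\begin{proposition}\label{uniq}
The map $\Theta_s$ is injective for all large $s$.
\end{proposition}

\begin{proof}
Otherwise there are a sequence $s\to\infty$, whose index we omit, and $u_1\neq u_2$ in $\cS_0$ with $\Theta_s(u_1)=\Theta_s(u_2)$. We pass to subsequences without further mention. Put $z=u_1-u_2$ and, for $j\ge0$,
\[
r_j=2^js,\qquad S_j=T_{p_j}=\Theta_{r_j}(u_1),\qquad S_j'=\Theta_{r_j}(u_2),\qquad\mathcal E_j=r_jQ_{p_j}B_1 .
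\]
Let $V_j=\min_c\fint_{\mathcal E_j}|z-c|^2$ be the variance of $z$ on $\mathcal E_j$.

\textbf{Step 1:} choice of a scale. Fix $s$. Since $\mathcal E_j\supset B_{r_j}$, we have $V_j>0$ for large $j$. By \eqref{slow}, $W_{p_j}=O(2^{j/4})$, and hence $V_j=O(2^{5j/2})$. So there is a first $j\ge0$ such that
\begin{equation}\label{first}
d(S_{j+1},S'_{j+1})>1\qquad\text{or}\qquad V_{j+1}<8V_j .
\end{equation}
For this $j$ we have $d(S_j,S_j')\le1$, and $V_j\ge8V_{j-1}$ if $j\ge1$. We write $r=r_j$ and $p=p_j$.

\textbf{Step 2:} normalization. For $i=1,2$ set
\[
\tau_i(y)=r^{-1}(u_i)_{0,T_p}(ry),\qquad\tilde u_i(x')=r^{-1}W_p\big(u_i(x)-p\cdot x\big),\quad x=rQ_px',
\]
and $\tilde z=\tilde u_1-\tilde u_2$. By \eqref{boost}, the shear $(y,\tau)\mapsto(y+\tau p,\tau)$ maps the region under the graph of $\tau_i$ onto the region under the graph of $\tilde u_i$. In particular $\tilde u_i\circ\Psi_i=\tau_i$, where $\Psi_i(y)=y+\tau_i(y)p$ is a $2$-Lipschitz homeomorphism of $\RN$.

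By \eqref{bd}, $\tau_1\to0$ and $\tau_2\to\xi\cdot y$, where $|\xi|=\lim\tanh d(S_j,S_j')<1$. Each $\Psi_i$ thus converges locally uniformly to an invertible linear map, and by degree theory so does its inverse. Hence $\tilde z$ converges locally uniformly to a linear function, which is nonzero if $\xi\ne0$.

Next we use the identities
\[
D^2F(p)=W_pQ_p^2,\qquad|Q_p^{-1}x|^2=W_p^{-2}\langle T_p,(x,|x|)\rangle\langle T_p,(-x,|x|)\rangle,\qquad W_p=|\langle T_p,T_0\rangle| .
\]
If $Z\ne0$ and $\langle Z,Z\rangle\le0$, the function $T\mapsto\log|\langle T,Z\rangle|$ is $1$-Lipschitz on $\HN$. It follows that, with $d=d(T_p,T_{p'})$,
\begin{equation}\label{mat}
e^{-4d}Q_p^2\le Q_{p'}^2\le e^{4d}Q_p^2,\qquad e^{-5d}D^2F(p)\le D^2F(p')\le e^{5d}D^2F(p).
\end{equation}
In the variable $x'$ the ellipsoid $\mathcal E_j$ is $B_1$. By \eqref{near} and \eqref{mat}, $\mathcal E_{j+1}$ tends to $B_2$, and $\mathcal E_{j-1}$ tends to $B_{1/2}$ if $j\ge1$.

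If $\xi\ne0$, then $j\ge1$ and $V_j/V_{j-1}\to4$, contrary to Step 1. So $\xi=0$. By \eqref{near}, $d(S_{j+1},S_{j+1}')\to0$, and \eqref{first} forces $V_{j+1}<8V_j$.

\textbf{Step 3:} a harmonic limit. We have $\dv(a\n z)=0$ with $a=\int_0^1D^2F(\n u_2+t\n z)\,dt$. Thus $\dv(\tilde a\n\tilde z)=0$ with $\tilde a=W_p^{-1}Q_p^{-1}aQ_p^{-1}$. Segments in $B_1$ correspond to geodesics of $\HN$, and hyperbolic balls are convex. So \eqref{mat} gives
\[
e^{-5\theta}I\le\tilde a\le e^{5\theta}I,\qquad\theta=\max\{\theta_1,\theta_2\},\quad\theta_i=d(\nu_i,T_p).
\]
By Lemma \ref{limit}, $\theta_i\to0$ locally in measure as a function of $y$. Lemma \ref{mom} then gives $e^{\theta_i}\to1$ in $L^n_{\rm loc}$ for every $n$. The same holds in the variable $x'$, because $\Psi_i$ is $2$-Lipschitz and $\Psi_i^{-1}$ is locally uniformly bounded.

Let $h_s=(\tilde z-c)/\sigma$, where the constants $c,\sigma$ are chosen so that $h_s$ has mean zero on $\mathcal E_{j+1}$ and variance $1$ on $B_1$. Its mean square on $\mathcal E_{j+1}$ is less than $8$. By Trudinger's theorem, $h_s$ is locally uniformly bounded in $B_2$. By Caccioppoli's inequality, $\tilde a\n h_s\cdot\n h_s$ is bounded in $L^1_{\rm loc}(B_2)$. H\"older's inequality shows that $\n h_s$ is bounded in $L^{3/2}_{\rm loc}$ and that $(\tilde a-I)\n h_s\to0$ in $L^1_{\rm loc}$. Hence $h_s$ converges in $L^2_{\rm loc}(B_2)$ to a harmonic function $h$. Expanding in spherical harmonics, the variance of $h$ on $B_t$ is $\sum_{n\ge1}c_nt^{2n}$ with $c_n\ge0$, and
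\begin{equation}\label{cn}
\sum c_n=1,\qquad\sum4^nc_n\le8 .
\end{equation}

\textbf{Conclusion.} If $j\ge1$ along the sequence, we also have $\sum4^{-n}c_n\le1/8$. Then $\sum(4^n/8+8/4^n)c_n\le2$. This is impossible, because each coefficient is at least $5/2$.

If $j=0$, the frame $T_p$ is balanced for both solutions. So the signed integral of $\Phi(y)=y\mathbf 1_{B_1}(y)$ over the region between the graphs of $\tau_1$ and $\tau_2$ is zero. The shear preserves volume and $\tau_i\to0$, so eventually
\[
\int_{B_{3/2}}\int_{\tilde u_2(x')}^{\tilde u_1(x')}\Phi(x'-\tau p)\,d\tau\,dx'=0 .
\]
Since $\tilde u_i\to0$, this gives $\int_{B_1}\tilde z\,x'\,dx'=o(1)\sup_{B_{3/2}}|\tilde z|$. As $\tilde z(0)=0$, the function $\tilde z/\sigma=h_s-h_s(0)$ is bounded in $B_{3/2}$. Therefore $\int_{B_1}h\,x'\,dx'=0$, that is, $c_1=0$. This contradicts \eqref{cn}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}(i)]
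For large $s$, the map $\Theta_s:\cS_0\to\HN$ is a continuous bijection by Lemmas \ref{exist} and \ref{theta} and Proposition \ref{uniq}. If $\Theta_s(u_k)\to T$, then $T$ is balanced at $(0,s)$ for every subsequential limit of $(u_k)$. By Lemma \ref{comp} this limit is $\Theta_s^{-1}(T)$. So $\Theta_s$ is a homeomorphism, and $\cS\cong\R\times\HN$.

Now let $u$ be a local minimizer that is not lightlike. By Proposition \ref{known}(a),(b), the minimizers for $((1-\frac1n)u,\rho^{(n)})$ in $B_k$ are regular there and converge to $u$ as $n\to\infty$. Lemma \ref{comp}, applied to a diagonal sequence, gives $u\in\cS$.
\end{proof}

For part (ii) we need a linear lemma. Let $2_*=\frac{2N}{N+2}$.

\begin{lemma}\label{lin}
Let $z\in C^1(\RN)\cap W^{2,2}_{\rm loc}(\RN)$ solve $a:D^2z+b\cdot\n z=f$. Assume that $a$ is continuous and symmetric, and that $a\to a_0>0$ and $\n z\to0$ at infinity. If $b,f\in L^{N,1}$ outside a ball, then $D^2z\in L^{N,1}$ outside a ball. If moreover $f=0$, then $\n z\in L^2(\RN)$.
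\end{lemma}

\begin{proof}
Multiply $z$ by a cutoff function that vanishes on a large ball, and modify $a$ and $b$ in that ball. We may then assume that $\sup|a-a_0|$ and $\|b\|_{L^{N,1}(\RN)}$ are as small as we wish and that $f\in L^{N,1}(\RN)$. If $f$ was zero, it now has compact support and so belongs to $L^{2_*}$.

Let $\Gamma$ be the fundamental solution of $a_0:D^2$ and $\mathcal G\phi=\n\Gamma*\phi$. The operator $\mathcal G$ is bounded from $L^{N,1}$ to the continuous fields vanishing at infinity, and from $L^{2_*}$ to $L^2$. The singular integral $\n\mathcal G$ is bounded on $L^{N,1}$ and on $L^{2_*}$. A Neumann series gives $\phi\in L^{N,1}$ with
\[
\phi+(a-a_0):\n\mathcal G\phi=f-b\cdot\n z .
\]
Write $\mathcal G\phi=\n z'$. Then $a:D^2(z-z')=0$, and $\n(z-z')$ is bounded and vanishes at infinity. By \eqref{CZ} with $q=2N$ and $r\to\infty$, we get $\n z=\mathcal G\phi$. Hence $D^2z\in L^{N,1}$.

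Moreover $\phi+\mathcal K\phi=f$, where $\mathcal K=(a-a_0):\n\mathcal G+b\cdot\mathcal G$ has norm at most $1/2$ on both $L^{N,1}$ and $L^{2_*}$. If $f\in L^{2_*}$, then $\phi=\sum_n(-\mathcal K)^nf\in L^{2_*}$, and so $\n z\in L^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}(ii)]
Theorem \ref{thm1} defines a map $\nu_\infty:\cS_0\to\HN$, and we must show that it is bijective. Given $\delta$, Proposition \ref{up} gives $G(0,\Theta_s(u),r)\le\delta$ for all $r\ge s$ and all $u\in\cS_0$, once $s$ is large. Letting $r\to\infty$ we get $\tanh d(\Theta_s(u),\nu_\infty(u))\le\delta$. So $\Theta_s\to\nu_\infty$ uniformly, and $\nu_\infty$ is continuous. For large $s$, the map $\nu_\infty\circ\Theta_s^{-1}$ stays at bounded distance from the identity of $\HN$. By degree theory it is onto.

Let $u_1,u_2\in\cS_0$ have the same slope $p$ at infinity. Lemma \ref{lin}, applied to $u_i-p\cdot x$ with $a=D^2F(\n u_i)$, shows that $D^2u_i\in L^{N,1}$ outside a ball. The difference $z=u_1-u_2$ solves $\dv(a\n z)=0$ with $a=\int_0^1D^2F(\n u_2+t\n z)\,dt$. This matrix is bounded, and $|\n a|$ is bounded by a multiple of $|D^2u_1|+|D^2u_2|$. By Lemma \ref{lin}, $\n z\in L^2(\RN)$. Hence $\n z$ is an $L^2$ limit of gradients of test functions, and $\int a\n z\cdot\n z=0$. Therefore $z=0$.
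\end{proof}

\section{Optimality of the results}

\begin{proof}[Proof of Proposition \ref{sharp}(i)--(iii)]
Fix $\psi\in C_c^\infty(B_1)$ with $|\n\psi|\le1$ and $\psi=x_1$ in $B_{1/4}$. Such a function is obtained by truncating $x_1$ at $\pm(\frac34-|x|)_+$ and mollifying. Given $a_1,\dots,a_n>0$, we define $u[a_1,\dots,a_n]\in C_c^\infty(B_1)$ by induction, starting from $u[a]=\psi\tanh a$.

Let $p=(\tanh a_1,0,\dots,0)$. The map $(4\cosh a_1)^{-1}\Lambda_p$ sends the graph of $u[a_2,\dots,a_n]$ to the graph of a smooth regular function that equals $p\cdot x$ outside a compact subset of $B_{1/4}$. We let $u[a_1,\dots,a_n]$ be this function in $B_{1/4}$, and $u[a_1]$ elsewhere.

The result vanishes at the origin, and its gradient there is $(\tanh\sum a_j,0,\dots,0)$. Thus $d(\nu(0),\nu_\infty)=\sum a_j$. Its mean curvature is supported on $n$ disjoint pieces of $M$. The $j$-th piece is congruent to a part of the graph of $u[a_j]$ over $B_1$, dilated by $\sigma_j=\prod_{i<j}(4\cosh a_i)^{-1}$.

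(i) Take $a_j=1$. The $L^{N,1}(M)$ norm of the mean curvature is subadditive and scale invariant, so it is at most $Cn$.

(ii) Take $a_j=1/(j+k)$. On the $j$-th piece, whose area is at most $\omega_N\sigma_j^N$, we have $|\rho|\le Ca_j/\sigma_j$. The numbers $a_j/\sigma_j$ increase, and $\sigma_{j+1}\le\sigma_j/4$. Hence $\|\rho\|_{L^{N,\kappa}(M)}^\kappa\le C_\kappa\sum a_j^\kappa$. This is small for large $k$, uniformly in $n$, whereas $\sum a_j\to\infty$ as $n\to\infty$.

(iii) Take $a_j=a$, call the resulting function $u_n$, and consider $u_n(x-x_0)-u_n(x+x_0)$ with $|x_0|=2$. At $X=(x_0,0)$ and $Y=(-x_0,0)$, for $R=1$, we have
\[
\|\nu(X)-\nu(Y)\|=2\sinh(na),\qquad l(X,Y)/r\le C(N,q,a)\,(4\cosh a)^n .
\]
If \eqref{two} held with an exponent $\vartheta\in[\alpha,1)$ in place of $1$, letting $n\to\infty$ would give $e^a\le(4\cosh a)^\vartheta$. This is false for large $a$.
\end{proof}

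\begin{proof}[Proof of Proposition \ref{sharp}(iv)]
Choose $k\ge1$ so that the space of spherical harmonics of degree $k$ has dimension at least $n$. Choose $\tau\in(0,1)$ with $W=(1-\tau^2)^{-1/2}$ so large that the positive root $\gamma$ of
\[
W^2\gamma(\gamma+N-2)=k(k+N-2)
\]
is at most $1/4$. Write $r=|x|$. Let $U$ be smooth and radial, constant near the origin, with $|\n U|\le\tau$ and $U=\tau r$ for $r\ge1$. Its mean curvature $\rho$ is smooth and equals $-(N-1)W\tau/r$ for $r\ge1$. The constants below may depend on these choices.

The linearized operator $\mathcal Lz=\dv(D^2F(\n U)\n z)$ is
\[
\mathcal Lz=W^3r^{1-N}(r^{N-1}z_r)_r+Wr^{-2}\Delta_{\mathbb S^{N-1}}z\qquad\text{for }r>1 .
\]
For a spherical harmonic $\omega$ of degree $k$ with norm at most $\e$, put $h_\omega=\chi(r)r^\gamma\omega$, where $\chi$ is smooth, vanishes near $0$ and equals $1$ for $r\ge1$. Then $|\mathcal Lh_\omega|\le C\e\mathbf 1_{B_1}$. Let $\psi>0$ be the radial solution of $-\mathcal L\psi=(1+r^2)^{-5/4}$ that vanishes at infinity. Direct integration gives $|D^i\psi|\le C(1+r)^{-1/2-i}$ for $i\le2$.

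For $z_\pm=h_\omega\pm K\e\psi$ and small $\e$, the mean curvature of $U+z_\pm$ differs from $\rho-\mathcal Lz_\pm$ by at most
\[
C\big(|\n z_\pm||D^2z_\pm|+|D^2U||\n z_\pm|^2\big)\le C_K\e^2(1+r)^{-5/2}.
\]
We fix $K$ large and then $\e$ small. The functions $U+z_\pm$ are then regular, with mean curvature at least $\rho$ for the plus sign and at most $\rho$ for the minus sign.

By Proposition \ref{known}(a), the minimizers for $(U+h_\omega,\rho)$ in large balls lie between these two functions. Lemma \ref{comp} gives $u_\omega\in\cS$ with $|u_\omega-U-h_\omega|\le K\e\psi$. By comparison, $u_\omega$ is the only solution with this property. Hence $\omega\mapsto u_\omega$ is continuous, again by Lemma \ref{comp}. It is injective because $\gamma>0$ and $\psi\to0$. So it embeds a closed ball of dimension at least $n$ in $\cS$.
\end{proof}

\end{document}
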